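\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\res}{{\upharpoonright}}

\title[Bases over a fixed field]{Elimination of germs and the existence of bases over a fixed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the strength, over $\ZF$, of the assertion that every vector space over one given field has a basis. Specifically, we
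\begin{enumerate}
\item show that this assertion provides canonical representatives for germs of transfinite sequences of vectors,
\item use these representatives to well-order the power set of every ordinal, and
\item conclude that the assertion is equivalent to the axiom of choice, whatever the field.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

In 1984, Blass \cite{blass} proved that the axiom of choice follows, in $\ZF$, from the statement that every vector space has a basis. He starts with a family $(X_i : i\in I)$ of disjoint non-empty sets and treats their members as indeterminates. The rational functions which are homogeneous of degree $0$ in each $X_i$ form a field, and from a basis for the span of the indeterminates over this field he reads off a non-empty finite subset of every $X_i$. This is the axiom of multiple choice, which is equivalent in $\ZF$ to the axiom of choice. The field in this argument is manufactured from the family, and the information about the $X_i$ is carried by the scalars. It is natural to ask what happens if the field is given in advance. Does the axiom of choice follow if every vector space over $\mathbb{Q}$ has a basis? What about $\mathbb{R}$, or the field with two elements? The question was left open by Blass's work, and it appears as Problem 6.1 in the recent list \cite{problems}.

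More is known if one asks for more than a bare basis. Bleicher \cite{bleicher} obtained multiple choice from the existence of complements for subspaces. Halpern \cite{halpern} obtained the axiom of choice from the statement that every spanning set contains a basis, and versions of his theorem for particular fields are in \cite{keremedis} and \cite{howard}. In each case the hypothesis makes the basis respect some prescribed structure, which can then be used to encode a choice problem. From the mere existence of bases over a fixed field only fragments of choice have been derived; see \cite{morillon} and \cite{howard-tachtsis}.

Our approach has a parallel in the theory of imaginaries. In their proof of conceptual completeness for continuous logic, Albert and Hart \cite{albert-hart} have to make an element of an unfamiliar sort definable from familiar ones. They approximate it by a sequence of canonical parameters. There is no preferred way to pick the sequence, but all the possible sequences have the same limit, and so their common class in a quotient of a product of sorts involves no choice at all. Our argument has a similar step. An element $x$ of a set $X$ will give us a sequence of solutions to smaller and smaller parts of the problem of choosing from $X$. The sequence depends on $x$, but its germ, that is, its class modulo eventual equality, does not. If imaginaries of this kind can be eliminated, then some term of the sequence is canonical.

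We prove that the answer to the question is positive for every field. Three things have to be arranged. The first is uniformity, since a basis for a direct sum need not give bases for the summands. In section \ref{sec:coordinates} we replace bases by a weaker notion which does pass to summands. The second is the elimination of germs, which is Theorem \ref{thm:germs}. Its proof glues copies of a product along the branches of a tree and then counts. Arguments of this shape are familiar in module theory, from Chase's work on products \cite{chase} and from the tree modules of \v{S}aroch \cite{saroch}; here the counting has to be done without choice. The third is to break a choice problem into parts to which the germs can be applied. We do this in section \ref{sec:primitives}, starting from the linear encoding of multiple choice that goes back to \cite{bleicher}. The pieces are put together in Theorem \ref{thm:canonical-element}, and the answer to the question is Theorem \ref{thm:main}.

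\section{Coordinates and Canonical Objects}\label{sec:coordinates}

We work in $\ZF$ throughout. We fix a field $F$, which is not assumed to be well-orderable, and all vector spaces are over $F$.

\begin{notation}
For a set $X$, we write $F^{(X)}$ for the space of finitely supported functions from $X$ to $F$, and we identify each $x\in X$ with its characteristic function. The support of $b\in F^{(X)}$ is $\supp(b)$. The set of non-empty finite subsets of $X$ is $\Fin(X)$.
\end{notation}

\subsection*{Coordinate Systems}

The following is the familiar notion of a dual basis, indexed by the vectors themselves.

\begin{definition}
A \emph{coordinate system} on a vector space $V$ is a family $(c_u : u\in V)$ of linear forms on $V$ such that for every $v\in V$,
\begin{enumerate}
\item the set $S(v)=\{u\in V : c_u(v)\neq 0\}$ is finite, and
\item $v=\sum_{u\in S(v)}c_u(v)\,u$.
\end{enumerate}
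\end{definition}

\begin{lemma}\label{lem:uniform}
Let $(V_i : i\in I)$ be a family of vector spaces, and suppose that $\bigoplus_{i\in I}V_i$ is a direct summand of a space with a basis. Then there is a function which assigns to each $i\in I$ a coordinate system on $V_i$.
\end{lemma}

\begin{proof}
Let $U$ be the larger space. Fix a basis $Z$ of $U$ and a projection of $U$ onto $\bigoplus_i V_i$, and let $\pi_i:U\to V_i$ be the resulting projections. For $z\in Z$, let $z^*(v)$ be the coefficient of $z$ in the expansion of $v$. Given $u,v\in V_i$, put
\[
c_u(v)=\sum_{z\in Z,\ \pi_i(z)=u}z^*(v).
\]
Only finitely many $z^*(v)$ are non-zero, so the sum makes sense, it is linear in $v$, and it vanishes for all but finitely many $u$. Applying $\pi_i$ to $v=\sum_z z^*(v)z$ gives $v=\sum_u c_u(v)u$.
\end{proof}

\subsection*{Ordinal Definability}

For a set $p$, let $\OD(p)$ be the class of sets which are definable from $p$ and finitely many ordinals. We use the following standard facts, which are theorems of $\ZF$ (see \cite{myhill-scott}).
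\begin{enumerate}
\item The relation $x\in\OD(p)$ is expressed by a single formula in $x$ and $p$.
\item There is a single formula which defines from $p$ a well-ordering of $\OD(p)$, for every $p$.
\item Any set which is definable from finitely many members of $\OD(p)$ belongs to $\OD(p)$.
\end{enumerate}
In particular, if a sequence indexed by an ordinal is in $\OD(p)$, then so are its terms and its initial segments. By (1) and (3), a definition of a member of $\OD(p)$ may itself refer to the class $\OD(p)$.

We will also need the following theorem of H.~Rubin. It is the only place where we reduce arbitrary sets to sets of ordinals.

\begin{theorem}[\cite{jech}, Theorem 9.1]\label{thm:rubin}
If the power set of every ordinal can be well-ordered, then the axiom of choice holds.
\end{theorem}

\section{Elimination of Germs}\label{sec:germs}

\subsection*{Germs of Sequences}

In this section $W$ is a vector space and $\lambda$ is a limit ordinal. We write $W^\lambda$ for the space of all $\lambda$-sequences from $W$. A sequence $w$ is \emph{null} if there is $\alpha<\lambda$ such that $w(\beta)=0$ whenever $\alpha\leq\beta<\lambda$. The null sequences form a subspace, and the cosets of this subspace are called \emph{germs}.

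\begin{definition}
An \emph{elimination of germs} for $W^\lambda$ is a linear map $\ell:W^\lambda\to W^\lambda$ such that
\begin{enumerate}
\item $\ell(w)=0$ whenever $w$ is null, and
\item $w-\ell(w)$ is null for every $w$.
\end{enumerate}
\end{definition}

Thus $\ell(w)$ is a representative of the germ of $w$ which depends only on that germ.

\begin{example}
Suppose that $W=F$ has two elements and $\lambda=\omega$. The range of an elimination of germs contains exactly one point from each class of the relation of eventual equality on $2^\omega$. Such a set does not have the Baire property, so some use of choice is unavoidable here.
\end{example}

\subsection*{The Tree Space}

We now attach to $W$ and $\lambda$ a single vector space whose coordinate systems yield eliminations of germs. It contains many copies of $W^\lambda$, any two of which overlap only in null sequences.

For a set $Y$, let $\aleph^*(Y)$ be the least ordinal $\theta>0$ such that no function maps a subset of $Y$ onto $\theta$. This exists by Hartogs' theorem, since an ordinal which is the image of a subset of $Y$ injects into the power set of $Y$. By recursion define sets $T_\alpha$ for $\alpha\leq\lambda$ and ordinals $\theta_\alpha$ for $\alpha<\lambda$ by
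\[
T_\alpha=\prod_{\beta<\alpha}\theta_\beta
\qquad\text{and}\qquad
\theta_\alpha=\aleph^*(T_\alpha\times W^\lambda\times\omega).
\]
Let $T=\bigcup_{\alpha<\lambda}T_\alpha$. We call the members of $T_\lambda$ \emph{branches}. Every member of $T$ can be extended by zeros to a branch. Since branches are sequences of ordinals, they are linearly ordered lexicographically.

Let $W^T$ be the space of all functions from $T$ to $W$. For each branch $\eta$ we have linear maps $\iota_\eta:W^\lambda\to W^T$ and $\rho_\eta:W^T\to W^\lambda$ given by
\[
\iota_\eta(w)(t)=
\begin{cases}
w(\alpha)&\text{if }t=\eta\res\alpha,\\
0&\text{if $t$ is not an initial segment of $\eta$,}
\end{cases}
\]
and
\[
\rho_\eta(v)(\alpha)=v(\eta\res\alpha).
\]
Notice that $\rho_\eta\iota_\eta$ is the identity.

\begin{definition}
The \emph{tree space} $V(W,\lambda)$ is the subspace of $W^T$ spanned by the vectors $\iota_\eta(w)$, where $\eta$ is a branch and $w\in W^\lambda$. For $v\in V(W,\lambda)$, we write $\br(v)$ for the set of branches $\eta$ such that $\rho_\eta(v)$ is not null.
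\end{definition}

\begin{lemma}\label{lem:finite-branches}
For every $v\in V(W,\lambda)$, the set $\br(v)$ is finite.
\end{lemma}

\begin{proof}
If $\eta$ and $\nu$ are distinct branches, then $\eta\res\alpha\neq\nu\res\alpha$ for all sufficiently large $\alpha<\lambda$, because $\lambda$ is a limit ordinal. Hence $\rho_\eta\iota_\nu(w)$ is null. It follows that if $v=\iota_{\nu_1}(w_1)+\cdots+\iota_{\nu_n}(w_n)$, then $\br(v)\subseteq\{\nu_1,\ldots,\nu_n\}$.
\end{proof}

\begin{theorem}[Elimination of Germs]\label{thm:germs}
Every coordinate system on $V(W,\lambda)$ determines an elimination of germs for $W^\lambda$, by a rule which is uniform in $W$, $\lambda$ and the coordinate system.
\end{theorem}

\begin{proof}
Let $(c_u)$ be the coordinate system. We will find a branch along which all the vectors needed to expand the copies of null sequences are themselves null.

For $\alpha<\lambda$, $t\in T_\alpha$ and $w\in W^\lambda$, let $v_{t,w}\in W^T$ be the function which has value $w(\beta)$ at $t\res\beta$ for each $\beta<\alpha$, and has value $0$ elsewhere. If $\eta$ is any branch extending $t$, then $v_{t,w}=\iota_\eta(w')$, where $w'$ agrees with $w$ below $\alpha$ and is $0$ from $\alpha$ on. So $v_{t,w}\in V(W,\lambda)$. Put
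\[
Z=\bigcup\{S(v_{t,w}) : t\in T,\ w\in W^\lambda\}
\qquad\text{and}\qquad
E_{t,w}=\bigcup_{u\in S(v_{t,w})}\br(u).
\]
Each $E_{t,w}$ is a finite set of branches, by Lemma \ref{lem:finite-branches}.

Fix $\alpha<\lambda$ and consider the set
\[
R_\alpha=\{\nu(\alpha) : \nu\in E_{t,w}\text{ for some }t\in T_\alpha\text{ and }w\in W^\lambda\}\subseteq\theta_\alpha .
\]
There is a function from a subset of $T_\alpha\times W^\lambda\times\omega$ onto $R_\alpha$: send $(t,w,n)$ to $\nu(\alpha)$, where $\nu$ is the $n$th member of $E_{t,w}$ in the lexicographic order, if there is one. By the definition of $\theta_\alpha$, we have $R_\alpha\neq\theta_\alpha$. We may therefore define a branch $\eta$ by
\[
\eta(\alpha)=\min(\theta_\alpha\setminus R_\alpha)\qquad(\alpha<\lambda).
\]
If $t\in T_\alpha$, then $\eta$ differs at $\alpha$ from every member of $E_{t,w}$. So $\eta$ belongs to none of the sets $E_{t,w}$, which means that
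\begin{equation}\label{eq:null}
\rho_\eta(u)\text{ is null for every }u\in Z.
\end{equation}

Now define $r:W^\lambda\to W^\lambda$ by
\[
r(w)=\sum_{u\in Z}c_u(\iota_\eta(w))\,\rho_\eta(u).
\]
The sum has only finitely many non-zero terms, and $r$ is linear. By \eqref{eq:null}, $r(w)$ is always null. Suppose that $w$ is itself null, say $w(\beta)=0$ for $\beta\geq\alpha$. Then $\iota_\eta(w)=v_{\eta\res\alpha,w}$, so $S(\iota_\eta(w))\subseteq Z$, and hence
\[
r(w)=\rho_\eta\Big(\sum_u c_u(\iota_\eta(w))\,u\Big)=\rho_\eta\iota_\eta(w)=w.
\]
Consequently $\ell(w)=w-r(w)$ is an elimination of germs. Every object in this construction was defined explicitly from the given ones, which gives the uniformity.
\end{proof}

\section{Decomposing a Choice Problem}\label{sec:primitives}

\subsection*{Primitives}

Let $X$ be a non-empty set. Let $\varepsilon:F^{(X)}\to F$ be the linear form which adds up the coefficients, and let $A_X$ be its kernel. Suppose that we are given a coordinate system $(c_u)$ on $A_X$. Sorting the vectors $u$ by their supports, we get for each $C\subseteq\Fin(X)$ a linear map $p_C:A_X\to A_X$,
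\[
p_C(a)=\sum_{\supp(u)\in C}c_u(a)\,u .
\]
The following properties are immediate from the definition.
\begin{enumerate}
\item[(P1)] $p_\emptyset=0$, and $p_{\Fin(X)}$ is the identity.
\item[(P2)] If $C$ and $D$ are disjoint, then $p_{C\cup D}=p_C+p_D$.
\item[(P3)] $p_C(a)=0$ whenever $C$ is disjoint from the finite set $\{\supp(u) : u\in S(a)\}$.
\end{enumerate}

\begin{definition}
A \emph{primitive} for $C\subseteq\Fin(X)$ is a function $q:X\to A_X$ such that
\[
q(y)-q(y')=p_C(y-y')\qquad\text{for all }y,y'\in X.
\]
\end{definition}

Primitives always exist. Indeed, each $x\in X$ gives one, namely
\[
q_C^x(y)=p_C(y-x).
\]
For $x,x'\in X$, the difference $q^x_C-q^{x'}_C$ is the constant function with value $p_C(x'-x)$. The difficulty is to single out a primitive without first choosing $x$.

\begin{example}
Suppose that $X$ is the set of vertices of a tree whose edges have been oriented. The differences $y-y'$ along the edges form a basis of $A_X$, and so give a coordinate system. If $C$ is a set of edges, then $q_C^x=q_C^{x'}$ exactly when the path from $x$ to $x'$ avoids $C$. So to specify one of the primitives $q_C^x$ is to specify a component of the forest obtained by deleting $C$. When $C$ consists of all the edges, this amounts to choosing a vertex, and the problem becomes easier as $C$ shrinks.
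\end{example}

\subsection*{Split Sets}

Now let $\kappa$ be an infinite ordinal. We order $2^\kappa$ lexicographically. The finite partial functions from $\kappa$ to $2$ can be listed in a sequence $(e_\alpha : \alpha<\mu)$ which is definable from $\kappa$. Put
\[
H_\alpha=\{s\in\Fin(2^\kappa) : \text{some member of $s$ extends }e_\alpha\}.
\]
These sets separate the points of $\Fin(2^\kappa)$. For if $x\in s\setminus s'$, then some finite part $e_\alpha$ of $x$ is extended by no member of $s'$, and so $H_\alpha$ contains $s$ but not $s'$.

Let $W_\kappa$ be the space of all functions from $2^\kappa$ to $F^{(2^\kappa)}$. If $X\subseteq 2^\kappa$, we regard a function from $X$ to $A_X$ as a member of $W_\kappa$ by giving it the value $0$ outside $X$.

\begin{definition}\label{def:datum}
A \emph{$\kappa$-datum} is a tuple $d$ consisting of the field $F$ together with
\begin{enumerate}
\item a function which assigns a coordinate system on $A_X$ to each non-empty $X\subseteq 2^\kappa$, and
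\item a function which assigns an elimination of germs $\ell_\lambda$ for $(W_\kappa)^\lambda$ to each limit ordinal $\lambda\leq\mu$.
\end{enumerate}
\end{definition}

For the rest of this section, fix a $\kappa$-datum $d$ and a non-empty $X\subseteq 2^\kappa$. The maps $p_C$ are computed from the coordinate system which $d$ assigns to $X$.

\begin{definition}
A set is \emph{canonical} if it belongs to $\OD(\langle d,X\rangle)$. A set $C\subseteq\Fin(X)$ is \emph{split} if it has a canonical primitive.
\end{definition}

\begin{lemma}\label{lem:split}\mbox{}
\begin{enumerate}
\item The empty set is split, and the union of two disjoint split sets is split.
\item If $\Fin(X)$ is split, then $X$ has a canonical element.
\end{enumerate}
\end{lemma}

\begin{proof}
The zero function is a primitive for $\emptyset$. By (P2), the sum of primitives for two disjoint sets is a primitive for their union. This proves (1).

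For (2), let $q$ be a canonical primitive for $\Fin(X)$. By (P1), we have $q(y)-q(y')=y-y'$ for all $y,y'\in X$. So the vector $b=y-q(y)\in F^{(X)}$ is the same for all $y\in X$, and it is therefore canonical. Since $q(y)\in A_X$, we have $\varepsilon(b)=1$. Hence $\supp(b)$ is a non-empty finite subset of $X$, and its least member is a canonical element of $X$.
\end{proof}

The next lemma is where we pass from a sequence which depends on a choice to a germ which does not.

\begin{lemma}\label{lem:limit}
Let $\lambda\leq\mu$ be a limit ordinal, and let $(D_\alpha : \alpha<\lambda)$ be a canonical decreasing sequence of subsets of $\Fin(X)$ with empty intersection. Then some $D_\alpha$ is split.
\end{lemma}

\begin{proof}
For $x\in X$, consider the sequence of primitives
\[
w^x=(q^x_{D_\alpha} : \alpha<\lambda)\in(W_\kappa)^\lambda .
\]
Let $x,x'\in X$. Since the $D_\alpha$ decrease to the empty set, all sufficiently late ones are disjoint from the finite set $\{\supp(u) : u\in S(x'-x)\}$. For these, $p_{D_\alpha}(x'-x)=0$ by (P3), and so $q^x_{D_\alpha}=q^{x'}_{D_\alpha}$. Thus $w^x-w^{x'}$ is null.

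It follows that $w=\ell_\lambda(w^x)$ is the same for all $x\in X$. So $w$ is definable from $d$, $X$ and $(D_\alpha : \alpha<\lambda)$, and is canonical. Take any $x\in X$. As $w^x-w$ is null, there is $\alpha<\lambda$ with $w(\alpha)=q^x_{D_\alpha}$. Then $w(\alpha)$ is both canonical and a primitive for $D_\alpha$.
\end{proof}

\begin{theorem}\label{thm:canonical-element}
$X$ has a canonical element.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:split}(2), we may assume that $\Fin(X)$ is not split. The plan is to cut it in two repeatedly, always keeping a part which is not split, until a single finite subset of $X$ remains.

Define a decreasing sequence $(C_\alpha : \alpha\leq\mu)$ as follows. Let $C_0=\Fin(X)$, let $C_\lambda=\bigcap_{\alpha<\lambda}C_\alpha$ at limit ordinals, and let
\[
C_{\alpha+1}=
\begin{cases}
C_\alpha\cap H_\alpha&\text{if this set is not split,}\\
C_\alpha\setminus H_\alpha&\text{otherwise.}
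\end{cases}
\]
Being split is a property definable from $d$ and $X$, so this sequence is canonical.

We show by induction that no $C_\alpha$ is split. This holds for $C_0$ by assumption. If $C_\alpha$ is not split, then by Lemma \ref{lem:split}(1) at least one of $C_\alpha\cap H_\alpha$ and $C_\alpha\setminus H_\alpha$ is not split, so $C_{\alpha+1}$ is not. Suppose that $\lambda\leq\mu$ is a limit ordinal and that no $C_\alpha$ with $\alpha<\lambda$ is split. The sets $C_\alpha\setminus C_\lambda$, for $\alpha<\lambda$, form a canonical decreasing sequence with empty intersection. By Lemma \ref{lem:limit}, one of them is split. If $C_\lambda$ were split too, then the corresponding $C_\alpha$ would be the union of two disjoint split sets, contrary to the induction hypothesis.

In particular $C_\mu$ is not split, so it is not empty. For every $\alpha<\mu$ it is either contained in $H_\alpha$ or disjoint from it. Since the $H_\alpha$ separate points, $C_\mu$ has exactly one member $s$. Then $s$ is a canonical non-empty finite subset of $X$, and its least member is the element we want.
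\end{proof}

\section{Bases and the Axiom of Choice}

The hypothesis is needed for only one space at a time, and we can name that space.

\begin{definition}
For an infinite ordinal $\kappa$, with $\mu$ and $W_\kappa$ as in section \ref{sec:primitives}, let
\[
U(F,\kappa)=\bigoplus_{\emptyset\neq X\subseteq 2^\kappa}A_X\ \oplus\bigoplus_{\substack{\lambda\leq\mu\\ \lambda\text{ limit}}}V(W_\kappa,\lambda).
\]
\end{definition}

\begin{theorem}\label{thm:local}
If $U(F,\kappa)$ is a direct summand of a space with a basis, then $2^\kappa$ can be well-ordered.
\end{theorem}

\begin{proof}
Lemma \ref{lem:uniform} gives a function which assigns a coordinate system to each of the displayed summands. By Theorem \ref{thm:germs}, the coordinate systems on the spaces $V(W_\kappa,\lambda)$ determine a family of eliminations of germs $\ell_\lambda$. So there is a $\kappa$-datum, and we fix one, $d$.

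By Theorem \ref{thm:canonical-element}, every non-empty $X\subseteq 2^\kappa$ meets $\OD(\langle d,X\rangle)$. Let $f(X)$ be the first member of $X$ in the definable well-ordering of that class. Then $f$ is a choice function for the non-empty subsets of $2^\kappa$, and Zermelo's argument turns it into a well-ordering of $2^\kappa$.
\end{proof}

We can now answer the question from the introduction.

\begin{theorem}[$\ZF$]\label{thm:main}
For any field $F$, the following are equivalent:
\begin{enumerate}
\item the axiom of choice;
\item every vector space over $F$ has a basis;
\item every vector space over $F$ is a direct summand of a vector space with a basis.
\end{enumerate}
\end{theorem}

\begin{proof}
That (1) implies (2) is the usual application of Zorn's lemma, and (2) trivially implies (3). If (3) holds, then by Theorem \ref{thm:local} the power set of every ordinal can be well-ordered, and (1) follows by Theorem \ref{thm:rubin}.
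\end{proof}

\begin{corollary}
Over $\ZF$, the existence of bases for all vector spaces over $\mathbb{Q}$ is equivalent to the axiom of choice. The same holds for $\mathbb{R}$, for $\mathbb{C}$ and for each finite field.
\end{corollary}

\begin{corollary}
If the axiom of choice fails, then over every field $F$ there is a vector space, definable from $F$, which has no basis.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:rubin} there is a least ordinal $\kappa$ such that $2^\kappa$ cannot be well-ordered. By Theorem \ref{thm:local}, $U(F,\kappa)$ has no basis.
\end{proof}

\begin{remark}
Sections \ref{sec:germs} and \ref{sec:primitives} make no use of division or commutativity, and neither does Lemma \ref{lem:uniform}. The same proof therefore shows that if $R$ is a ring with $1\neq0$, and every left $R$-module is a direct summand of a free module, then the axiom of choice holds. In particular, Theorem \ref{thm:main} is true for division rings.
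\end{remark}

\begin{remark}
Theorem \ref{thm:rubin} depends on the axiom of foundation and fails in set theory with atoms. We do not know whether, in the presence of atoms, the existence of bases over a fixed field implies the axiom of multiple choice. The obstacle is that the finite subsets of an arbitrary set need not be separated by a well-ordered family such as $(H_\alpha : \alpha<\mu)$.
\end{remark}

\end{document}
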